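\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}

\def\CC{{\mathbb C}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Qbar{{\overline{\QQ}}}
\def\Acal{{\mathcal A}}
\def\Ccal{{\mathcal C}}
\def\Ecal{{\mathcal E}}
\def\Ocal{{\mathcal O}}
\def\1{{\mathbf 1}}
\def\div{\mathrm{div}}
\def\Pic{\mathrm{Pic}}
\def\PrePer{\mathrm{PrePer}}
\def\Res{\mathrm{Res}}
\def\st{\mathrm{st}}
\def\tr{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Preperiodic Points in Groups of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a rational map $\psi$ on $\PP^1$ of degree at least two, we show that its preperiodic points are almost independent in algebraic groups. If $\psi$ is non-exceptional and defined over $\Qbar$, the images of any $M$ preperiodic points under a fixed correspondence with a semiabelian variety generate a group of rank $\gg M/\log^2M$. A complex rational map of degree $d$ which is not a monomial has $O_d(r^{3/2}\log^2r)$ preperiodic points in any multiplicative group of rank $r$. Any $M$ preperiodic points of a polynomial over $\Qbar$ span a $\QQ$-vector space of dimension $\gg M/\log M$. The proofs use a large sieve inequality for points of small height, which also bounds the sum of the squared errors in the convergence of canonical heights to the Arakelov-Zhang pairing.
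\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results} Let $\psi:\PP^1\to\PP^1$ be a rational map of degree $d\geq2$ over $\Qbar$, with canonical height $h_\psi$ and set of preperiodic points $\PrePer(\psi)$. We call $\psi$ \emph{exceptional} if it is conjugate to $z^{\pm d}$, to plus or minus a Chebyshev polynomial, or to a Latt\`es map.

Given a second map $\varphi$, Petsche-Szpiro-Tucker \cite{PST} showed that $h_\varphi(x)$ tends to the Arakelov-Zhang pairing $\langle\varphi,\psi\rangle$ as $x$ runs through $\PrePer(\psi)$. Thus two maps with nonzero pairing share only finitely many preperiodic points. When $\varphi$ is exceptional, this says that few points of $\PrePer(\psi)$ come from the torsion subgroup of an algebraic group, which has rank zero. In this paper we consider subgroups $\Gamma$ of any finite rank $r=\dim_\QQ\Gamma\otimes\QQ$. Any $r$ points lie in such a group. Our first result says that, up to logarithms, no more than this can be preperiodic.

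\begin{thm}\label{MainThm}
Let $\psi$ be a non-exceptional rational map over $\Qbar$, let $G$ be a semiabelian variety over $\Qbar$, and let $\Ccal\subset\PP^1\times G$ be an irreducible curve on which both projections are nonconstant. There is a constant $C$ such that, for every $r\geq2$ and every subgroup $\Gamma\subset G(\Qbar)$ of rank at most $r$,
\[
\#\Big\{(x,P)\in\Ccal(\Qbar)\ \Big|\ P\in\Gamma,\ h_\psi(x)\leq\frac{1}{Cr\log^2r}\Big\}\leq Cr\log^2r.
\]
If $G$ is an abelian variety, both occurrences of $\log^2r$ may be replaced by $\log r$.
\end{thm}

The group $\Gamma$ need not be finitely generated, and $C$ does not depend on the degrees or heights of its elements. For the multiplicative group we also obtain bounds which are uniform in the map.

\begin{thm}\label{UniformThm}
For each $d\geq2$ there is a constant $C(d)$ with the following property. Let $\psi\in\CC(z)$ have degree $d$ and not be of the form $cz^{\pm d}$, and let $\Gamma\subset\CC^\times$ be a subgroup of rank at most $r$, where $r\geq2$. Then
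\[
|\PrePer(\psi)\cap\Gamma|\leq C(d)\,r^{3/2}\log^2r.
\]
If $0$ and $\infty$ are preperiodic, then $|\PrePer(\psi)\cap\Gamma|\leq C(d)\,r\log^2r$.
\end{thm}

For polynomials there is an additive counterpart.

\begin{thm}\label{LinearThm}
Let $\psi\in\Qbar[z]$ have degree at least two. There is a constant $C$ such that, for every $r\geq2$ and every $\QQ$-vector space $V\subset\Qbar$ of dimension at most $r$,
\[
\#\Big\{x\in V\ \Big|\ h_\psi(x)\leq\frac{1}{Cr\log r}\Big\}\leq Cr\log r.
\]
\end{thm}

We do not know whether the second bound of Theorem~\ref{UniformThm} holds without the hypothesis on $0$ and $\infty$, or whether Theorem~\ref{LinearThm} holds for all rational maps.

All three theorems rest on one inequality, of which the following is the simplest instance. Here $h(\varphi)$ is the projective height of the coefficients of $\varphi$.

\begin{thm}\label{PairingThm}
Let $\varphi$ and $\psi$ be rational maps over $\Qbar$ with degrees between $2$ and $d$, and put $H_0=1+h(\varphi)+h(\psi)$. If $M\geq2$ and $x_1,\dots,x_M$ are distinct points with $h_\psi(x_i)\leq1/M$, then
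\[
\sum_{i=1}^M\big(h_\varphi(x_i)-\langle\varphi,\psi\rangle\big)^2\ll_d H_0\langle\varphi,\psi\rangle\log M+H_0^2/M.
\]
\end{thm}

\subsection{Examples} In $\S$~\ref{ExampleSection} we discuss the following special cases.
\begin{itemize}
\item Cyclotomic numbers show that the bounds $r\log^2r$ in Theorem~\ref{UniformThm} and $r\log r$ in Theorem~\ref{LinearThm} cannot be replaced by $o(r\log\log r)$.
\item A multiplicative group of rank $r$ contains the $x$-coordinates of at most $Cr^{3/2}\log^2r$ torsion points of a complex elliptic curve, with $C$ absolute.
\item For a non-exceptional map over a number field, the conjugates of a preperiodic point of degree $D$ generate a multiplicative group of rank $\gg D/\log^2D$.
\end{itemize}

\subsection{Summary of methods} By the arithmetic Hodge index theorem, the intersection form gives a semi-inner product on metrized line bundles of degree zero on a curve. We attach a vector in this space to each of $M$ small points. Distinct points have nonnegative local intersection numbers, and this forces the vectors to satisfy Bessel's inequality with a constant of order $\log M$ (Theorem~\ref{Sieve}).

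This constant does not depend on any number field. We may therefore test the inequality against bundles built from the points themselves. The outcome is that the images of the points in a Mordell-Weil group, or under the Minkowski embedding, are spread over many orthogonal directions. The multiplicative group is harder, because the height is an $L^1$ norm and a point may be extremely close to $0$ or $\infty$ at a few places. We show that few points can do this at the same place. We then either use these places to produce independent points, or remove them by random sampling.

\subsection{Related work by other researchers} The closest earlier result is Baker's theorem \cite{Baker} that a number field of degree $D$ contains $O(D\log D)$ points of height $h_\psi\leq c/D$. Theorem~\ref{LinearThm} replaces the field by an arbitrary vector space, at the cost of a logarithm in the height threshold. Benedetto \cite{Benedetto} and Yap \cite{Yap} give related bounds in terms of the number of bad places.

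Uniform bounds for common preperiodic points of two maps were obtained in special families by DeMarco-Krieger-Ye (see \cite{DKY}), and recently in general by Ji-Yap \cite{JiYap}; see also DeMarco-Mavraki \cite{DeMarcoMavraki}. These results contain the case of Theorem~\ref{UniformThm} in which $\Gamma$ has rank zero. We do not use them. When $\psi$ is exceptional, our counting problem is a case of the Mordell-Lang problem, for which uniform bounds are known \cite{ESS, GGK, HanLuoYu}. The general bounds obtained in that way are at best exponential in $r$. The analogous question for CM points has been studied by Buium-Poonen \cite{BuiumPoonen} and Pila-Tsimerman \cite{PilaTsimerman}. For a general rational map we know of no earlier bound which is polynomial in $r$.

Theorem~\ref{Sieve} is a weighted form of the regularized energy inequality of Favre-Rivera-Letelier \cite{FRL}, which was applied to unlikely intersections by Fili \cite{Fili} and in \cite{DKY}. Its dual form comes from the usual duality principle of the large sieve \cite{Montgomery}. The use of the Hodge index theorem to bound angles in a Mordell-Weil group goes back to Mumford \cite{Mumford}.

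\section{Algebraic Preliminaries}

\subsection{Ranks of matrices} We need two classical inequalities; see \cite{Alon} and \cite{FanHoffman}.

\begin{lem}\label{RankLem}
Let $A=(A_{ji})$ be a real square matrix of rank at most $r$.
\begin{quote}
{\bf (a)} $(\tr A)^2\leq r\sum_{i,j}A_{ji}^2$. \\
{\bf (b)} $\sum_j\big(|A_{jj}|/\sum_i|A_{ji}|\big)\leq r$, where $j$ runs over the nonzero rows.
\end{quote}
\end{lem}
\begin{proof}
There are at most $r$ nonzero eigenvalues, and the sum of their squared moduli is at most $\sum A_{ji}^2$. This gives {\bf (a)}. For {\bf (b)}, scale each nonzero row to have $\ell^1$-norm $1$ and nonnegative diagonal entry. All eigenvalues then have modulus at most $1$, so the trace is at most $r$.
\end{proof}

\subsection{Specialization}\label{SpecSect} It suffices to prove Theorem~\ref{UniformThm} over $\Qbar$. Indeed, let $x_1,\dots,x_M\in\Gamma$ be distinct preperiodic points, and write $\psi$ as a quotient of coprime forms. Consider the $\QQ$-algebra generated by the nonzero coefficients, the resultant, the $x_i$, the differences $x_i-x_j$ for $i\neq j$, and the inverses of all of these. It admits a homomorphism to $\Qbar$. The specialized map has degree $d$ and is not a monomial. The specialized points are distinct and nonzero, and all preperiodicity relations and multiplicative relations persist.

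\section{Local Considerations}

\subsection{Notation} Let $K$ be a totally imaginary number field over which our data are defined; we enlarge it whenever convenient. Give the set $\Omega$ of its places the measure $dv$ for which $v$ has mass $[K_v:\QQ_v]/[K:\QQ]$. The archimedean places have total mass $1$. When $K$ is enlarged, functions on $\Omega$ are pulled back and their integrals do not change. The standard height is $h_\st(x)=\int\log^+|x|_v\,dv$.

Let $X$ be a smooth, projective, geometrically connected curve over $K$, and let $X_v$ be its Berkovich analytification over $\CC_v$. By a \emph{bundle} we mean an integrable adelic metrized $\QQ$-line bundle in the sense of Zhang \cite{Zhang}, and we write tensor products additively. A bundle $N$ has a height function $h_N$ and curvature measures $c_1(N)_v=\delta_{\div(s)}-dd^c\log\|s\|_v$, where $s$ is any nonzero rational section \cite{ChambertLoir}. We write $(\Ocal,F)$ for the trivial line bundle with $-\log\|1\|_v=F_v$.

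Let $L_\varphi$ denote $\Ocal(1)$ with the canonical metric of a rational map $\varphi$. A bundle on $X$ is \emph{dynamical} if it is a positive rational multiple of the pullback, by a nonconstant morphism, either of some $L_\varphi$ or of a canonically metrized symmetric ample bundle on an abelian variety.

Fix a nonconstant morphism $\pi:X\to\PP^1$ and put
\[
L=\pi^*L_\psi/\deg(\pi),\qquad \mu_v=c_1(L)_v.
\]
Fix also a nonconstant function $u\in K(X)$ of degree $d_u$, with divisor of zeros $\div_0(u)$ and divisor of poles $\div_\infty(u)$. Write $Z=\log|u|_v$, viewed as a function on $X_v$, and set
\[
\eta_0=h_L(\div_0(u)),\qquad\eta_\infty=h_L(\div_\infty(u)),\qquad\eta=\eta_0+\eta_\infty.
\]

\subsection{Truncated logarithms} A \emph{disc at} $y\in X(K)$ is an open set $U\subset X_v$ together with an isomorphism $t$, defined over $K_v$, from $U$ onto the open unit disc, with $t(y)=0$. For $0<\epsilon<1$ let $\rho=\log^+(\epsilon/|t|)$ on $U$ and $\rho=0$ elsewhere. Then $dd^c\rho=\nu-\delta_y$. Here $\nu$ is the uniform measure on the circle $|t|=\epsilon$ if $v$ is archimedean, and the Dirac measure at the boundary point of $\{|t|<\epsilon\}$ otherwise. If $g$ is continuous and subharmonic on $U$, then
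\begin{equation}\label{Jensen}
\int\rho\,dd^cg=\int g\,d\nu-g(y);
\end{equation}
see \cite{BakerRumely} for the non-archimedean case. When $U$ is a residue disc of a smooth model we also allow $\epsilon=1$. The function $\rho$ then defines the model metric on $\Ocal(y)$.

\subsection{Uniform estimates on discs} The next proposition collects the H\"older continuity estimates that we need.

\begin{prop}\label{LocalProp}
Fix a finite set of dynamical bundles on $X$ which contains $L$. There are numbers $\ell_v\geq0$, almost all zero and at least $1$ for archimedean $v$, with the following property. Put $H=\int\ell_v\,dv$. After any enlargement of $K$, each $y\in X(K)$ has a disc $(U_v,t_v)$ at each place $v$ such that the following hold.

{\bf (a)} On $U_v$, the curvature of each bundle in the set is $dd^cg$ for a continuous function $g$ with $|g-g(y)|\leq\ell_v|t_v|^{1/\ell_v}$. If $\ell_v=0$, then $g$ is constant and $U_v$ is a residue disc of a fixed smooth model.

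{\bf (b)} On $U_v$ we have $|u-u(y)|_v\leq|t_v|$ if $|u(y)|_v\leq1$, and $|1/u-1/u(y)|_v\leq|t_v|$ otherwise.

{\bf (c)} $\mu_v\{|Z|\geq s\}\leq2e^{-s/\ell_v}$ for $s>0$, where the right-hand side is $0$ if $\ell_v=0$.

{\bf (d)} We have $\eta\leq H$. If $h_L(y)\leq1$, then $h_\st(u(y))\leq H$, and $\int\log|dt_v(\tau)|_v\,dv\leq H$ for each nonzero $K$-rational tangent vector $\tau$ at $y$.

If $X=\PP^1$, $\pi=u=z$, and the set is $\{L_\varphi,L_\psi\}$ for maps of degree at most $d$, then one can take $H\ll_d1+h(\varphi)+h(\psi)$.
\end{prop}
\begin{proof}
We begin with the last case. Let $t_v=z-y$ if $|y|_v\leq1$, and $t_v=1/z-1/y$ otherwise, so that {\bf (b)} is clear. Let $\Phi$ be a homogeneous lift of $\varphi$, of degree $d'$, and use maximum norms. Put
\[
a_v=\log\frac{\|\Phi\|_v^{2d'}}{|\Res(\Phi)|_v}+c\1_{v\mid\infty},\qquad w(x)=\frac1{d'}\log\frac{\|\Phi(x)\|_v}{\|\Phi\|_v\|x\|_v^{d'}},
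\]
with $c=c(d)$ so large that $a_v\geq1$ for $v\mid\infty$. Then $a_v\geq0$ and $\int a_v\,dv=2d'h(\varphi)+c$.

The usual resultant identities give a constant $C_1=C_1(d)$ such that $|w|\leq C_1a_v$, and such that $\varphi$ is $e^{C_1a_v}$-Lipschitz for the chordal distance. They also show that $w$ is $e^{C_1a_v}$-Lipschitz if $v$ is archimedean, and is constant on open discs of radius $e^{-a_v}$ otherwise. Up to a constant, the potentials of the canonical and standard metrics differ by $W=\sum_{n\geq0}(d')^{-n}w\circ\varphi^n$. Suppose that $z$ and $y$ are at distance less than $e^{-(C_1+1)ma_v}$, where $m\geq0$. Between these two points, the terms with $n<m$ change by $O(2^{-m})$ in total if $v$ is archimedean, and do not change otherwise. The remaining terms contribute $O(a_v2^{-m})$. Thus $|W(z)-W(y)|\ll_da_v2^{-m}$. This gives {\bf (a)} for $L_\varphi$ whenever $\ell_v\geq C_2(d)a_v$, and we treat $L_\psi$ in the same way.

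By {\bf (a)} and $(\ref{Jensen})$ with $\epsilon=e^{-s/2}$,
\begin{equation}\label{SmallMass}
\mu_v\{|t_v|\leq e^{-s}\}\leq(2\ell_v/s)e^{-s/(2\ell_v)}.
\end{equation}
Applying this at $0$ and $\infty$, and replacing $\ell_v$ by $4\ell_v$, gives {\bf (c)}. Finally, $|h_\st-h_\psi|\ll_d1+h(\psi)$, and $|dt_v(\tau)|_v\leq1$ for the coordinate tangent vector. The choice of $\tau$ is immaterial by the product formula. Hence {\bf (d)} holds after increasing the archimedean $\ell_v$ by $O_d(1+h(\psi))$.

For general $X$, choose a finite set $S$ of places containing the archimedean ones, such that outside $S$ the curve has a smooth model which induces all the metrics and to which $u$ extends as a finite morphism. For $v\notin S$, put $\ell_v=0$ and let $t_v$ be a formal parameter along the section through $y$. Then {\bf (a)}, {\bf (b)} and {\bf (c)} are clear.

For $v\in S$, fix a projective embedding of $X$. By the Jacobian criterion and the implicit function theorem, there is a constant $c_v\in K^\times$ such that every $y$ has a disc with $t_v=c_v(z-z(y))$, for a suitable affine coordinate $z$, and with $t_v^{-1}$ Lipschitz uniformly in $y$. Increasing $|c_v|_v$ gives {\bf (b)}. The telescoping argument above applies to any polarized dynamical system and shows that its canonical metric is H\"older continuous. So {\bf (a)} holds when $\ell_v$ is large, and {\bf (c)} follows from $(\ref{SmallMass})$ at the zeros and poles of $u$. The integral in {\bf (d)} is at most a Weil height of $y$ for the cotangent bundle plus $O(1)$. Since $L$ is ample, {\bf (d)} holds when the archimedean $\ell_v$ are large.
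\end{proof}

\section{Global Considerations}

\subsection{Preliminaries} We normalize intersection numbers so that they do not change when $K$ is enlarged. If $s$ is a nonzero rational section of $N$, then by \cite{CLT}
\begin{equation}\label{Induction}
N\cdot N'=h_{N'}(\div(s))-\iint\log\|s\|_v\,c_1(N')_v\,dv.
\end{equation}
We have $L_\varphi\cdot L_\psi=\langle\varphi,\psi\rangle$ and $L^2=0$, and $N^2\geq0$ for every dynamical bundle $N$; see \cite{Zhang, PST}.

For $N$ of degree zero, the arithmetic Hodge index theorem \cite{Faltings, Hriljac, YuanZhang} states that
\begin{equation}\label{Hodge}
\|N\|^2:=-N^2=\hat h_J(N)+\int\Ecal(c_1(N)_v)\,dv.
\end{equation}
Here $\hat h_J\geq0$ is a quadratic N\'eron-Tate height on $\Pic^0(X)$, and $\Ecal$ is the Dirichlet energy of a measure of total mass zero, which is positive unless the measure vanishes. In particular $|N\cdot N'|\leq\|N\|\|N'\|$ for real linear combinations of bundles of degree zero. Note also that $\|L_\varphi-L_\psi\|^2=2\langle\varphi,\psi\rangle$.

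\subsection{The large sieve}\label{SieveSect} We say that distinct points $y_1,\dots,y_M\in X(K)$ form a \emph{small set} if $M\geq2$ and $h_L(y_i)\leq1/M$ for all $i$. Given such a set, write $\lambda=\log M$ and $Z_i(v)=\log|u(y_i)|_v$, with the convention that $Z_i=0$ if $y_i$ is a zero or pole of $u$. Using the discs of Proposition~\ref{LocalProp}, let $\rho_{i,v}$ and $\nu_{i,v}$ be the truncated logarithm and the measure at $y_i$ with radius
\[
\epsilon_{i,v}=M^{-\ell_v}e^{-|Z_i(v)|}.
\]
Let $D_i$ be the bundle $\Ocal(y_i)$ with $-\log\|1\|_v=\rho_{i,v}$. It is semipositive, with curvature $\nu_{i,v}$. Put $\xi_i=D_i-L$.

Suppose that $N$ has the same curvature as one of the bundles in Proposition~\ref{LocalProp}. Then $(\ref{Jensen})$, $(\ref{Induction})$ and part {\bf (a)} of that proposition give
\begin{equation}\label{DN}
D_i\cdot N-h_N(y_i)=\iint\rho_{i,v}\,c_1(N)_v\,dv\in[0,H/M].
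\end{equation}

\begin{thm}\label{Sieve}
Let $y_1,\dots,y_M$ be a small set. For every bundle $N$ of degree zero, over any finite extension of $K$,
\[
\sum_{i=1}^M(\xi_i\cdot N)^2\leq2H(\lambda+7)\|N\|^2.
\]
\end{thm}
\begin{proof}
For $i\neq j$ we have $D_i\cdot D_j\geq0$ by $(\ref{Induction})$, since the functions $\rho$ and the measures $\nu$ are nonnegative. Since $\rho_{i,v}$ vanishes on the support of $\nu_{i,v}$, we also have $D_i^2=h_{D_i}(y_i)$. The fiber of $\Ocal(y_i)$ at $y_i$ is the tangent line, on which the metric is $\|\tau\|_v=|dt_v(\tau)|_v/\epsilon_{i,v}$. As $\int|Z_i|\,dv=2h_\st(u(y_i))$, Proposition~\ref{LocalProp}~{\bf (d)} gives
\[
D_i^2=\int\big(\log\epsilon_{i,v}-\log|dt_v(\tau)|_v\big)\,dv\geq-(\lambda+3)H.
\]
By $(\ref{DN})$ we have $D_i\cdot L\leq2H/M$. Hence for real numbers $c_i\geq0$,
\begin{align*}
\Big\|\sum c_i\xi_i\Big\|^2&=-\Big(\sum c_iD_i\Big)^2+2\Big(\sum c_i\Big)\Big(\sum c_iD_i\cdot L\Big)\\
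&\leq(\lambda+3)H\sum c_i^2+\frac{4H}{M}\Big(\sum c_i\Big)^2\leq(\lambda+7)H\sum c_i^2.
\end{align*}
Separating positive and negative parts gives the same bound, with an extra factor of $2$, for all real $c_i$. Now take $c_i=\xi_i\cdot N$ and use
\[
\sum c_i^2=\Big(\sum c_i\xi_i\Big)\cdot N\leq\Big\|\sum c_i\xi_i\Big\|\,\|N\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PairingThm}]
Use the last case of Proposition~\ref{LocalProp}, and take $N=L_\varphi-L_\psi$. Then $\|N\|^2=2\langle\varphi,\psi\rangle$, and $(\ref{DN})$ gives $\xi_i\cdot N=h_\varphi(x_i)-\langle\varphi,\psi\rangle+O(H/M)$. Apply Theorem~\ref{Sieve}.
\end{proof}

\subsection{Bundles depending only on $|u|$} Let $F_v:\RR\to\RR$ be continuous piecewise linear functions, constant near $\pm\infty$ and zero for almost all $v$. Computing on $\PP^1$ with $(\ref{Induction})$ and pulling back by $u$, we find
\begin{equation}\label{RadialNorm}
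\|(\Ocal,F(Z))\|^2=d_u\iint F_v'(s)^2\,ds\,dv.
\end{equation}
For a finitely supported function $m:\Omega\to\RR$, let $E_m$ be $\Ocal(\div_\infty(u))$ with $-\log\|1\|_v=(Z-m_v)^+$. In the same way $E_m^2=-d_u\int m_v\,dv$. Applying $(\ref{Induction})$ to the section $1$ of $E_m$, and to the section $u$ of the trivial bundle, gives
\begin{equation}\label{LE}
L\cdot E_m=\eta_\infty+\iint(Z-m_v)^+d\mu_v\,dv,\qquad\iint Z\,d\mu_v\,dv=\eta_0-\eta_\infty.
\end{equation}
Since $2x^+=|x|+x$, these formulas combine to
\begin{equation}\label{Distance}
\|E_m-d_uL\|^2=d_u\Big(\eta+\iint|Z-m_v|\,d\mu_v\,dv\Big).
\end{equation}
Define
\[
p(v,s)=\mu_v\{Z>s\},\qquad\beta=\iint p(1-p)\,ds\,dv.
\]
If each $m_v$ is a median of $Z$ with respect to $\mu_v$, then $\int|Z-m_v|\,d\mu_v=\int\min\{p,1-p\}\,ds$, and therefore
\begin{equation}\label{Median}
\|E_m-d_uL\|^2\leq d_u(\eta+2\beta).
\end{equation}

\subsection{The pairing with the squaring map} Let $\sigma(z)=z^2$. The uniformity in Theorem~\ref{UniformThm} comes from the following estimate.

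\begin{lem}\label{GapLem}
If $\psi\in\Qbar(z)$ has degree $d\geq2$ and is not of the form $cz^{\pm d}$, then $\langle\sigma,\psi\rangle\gg_d1+h(\psi)$.
\end{lem}
\begin{proof}
Put $I=L_\sigma\cdot\psi^*L_\sigma$ and $N=L_\sigma-L_\psi$. Since $\psi^*L_\psi=dL_\psi$ and $\|\psi^*N\|^2=d\|N\|^2$,
\[
2I/d=\|d^{-1}\psi^*L_\sigma-L_\sigma\|^2=\|d^{-1}\psi^*N-N\|^2\leq4\|N\|^2=8\langle\sigma,\psi\rangle.
\]
If $\Psi$ is a homogeneous lift of $\psi$, then $I=\iint\log\|\Psi(z,1)\|_v\,c_1(L_\sigma)_v\,dv$. The inner integral equals $\log\|\Psi\|_v$ at the non-archimedean places, so Mahler's inequality gives $I\geq h(\psi)-d\log2$.

On the other hand, by equidistribution \cite{FRL}, $I$ is the limit of $h_\st(\psi(\zeta))$ along any sequence of distinct roots of unity $\zeta$. Bombieri-Zannier \cite{BombieriZannier} proved that an irreducible curve in $\GG_m^2$ which is not a translate of a subtorus has only finitely many points of height less than a positive constant depending only on its degree. Applied to the graph of $\psi$, this gives $I\gg_d1$. The two lower bounds for $I$ prove the lemma.
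\end{proof}

\section{Rank Bounds}

We keep the notation of $\S$~\ref{SieveSect}. It suffices to bound the size of small sets. Indeed, if every small set with a given property satisfies $M\ll r^a\log^bM$, then there is no such set with $M=\lceil C'r^a\log^br\rceil$ for a suitable constant $C'$. This gives bounds of the form stated in the introduction. In each proof we may assume that $M$ is larger than any constant of the permitted kind.

\subsection{Vector spaces}

\begin{proof}[Proof of Theorem~\ref{LinearThm}]
Take $X=\PP^1$ and $\pi=u=z$, and let $x_1,\dots,x_M\in V$ be a small set. Constants may depend on $\psi$. We have $h_\psi(x)=\int G_v(x)\,dv$, where $G_v=\lim d^{-n}\log^+|\psi^n|_v\geq0$. Choose $R$ such that $G_v(z)\geq2$ whenever $v\mid\infty$ and $|z|_v>R$. Since $\sum h_\psi(x_i)\leq1$, the set $\Omega'$ of archimedean places at which all $|x_i|_v\leq R$ has measure at least $1/2$.

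Identify $K_v$ with $\CC$ for $v\in\Omega'$, and regard the $x_i$ as vectors in the real Hilbert space $L^2(\Omega',\CC)$. Let $b$ be the vector with $b_v=\int z\,d\mu_v$. Fix a smooth, compactly supported function $\chi:\CC\to\CC$ with $\chi(z)=z$ for $|z|\leq R+1$. For $v\in\Omega'$ and large $M$, this disc contains the supports of $\mu_v$ and $\rho_{i,v}$.

Given $w\in L^2(\Omega',\CC)$, let $N=(\Ocal,F)$, where $F_v=\operatorname{Re}(\bar w_v\chi)$ on $\Omega'$ and $F_v=0$ elsewhere. Then $\|N\|^2\ll\|w\|^2$, and $\xi_i\cdot N=\langle x_i-b,w\rangle$ by the mean value property. So Theorem~\ref{Sieve} gives $\sum_i\langle x_i-b,w\rangle^2\ll\lambda\|w\|^2$. The vectors $x_i-b$ span a real space of dimension at most $r+1$. Summing over an orthonormal basis of this space, we obtain
\[
\sum_i\|x_i-b\|^2\ll r\lambda.
\]

Now take instead $F_v=|\chi-b_v|^2$ on $\Omega'$. Then $\|N\|\ll1$, so Theorem~\ref{Sieve} and the Cauchy-Schwarz inequality give
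\[
\frac1M\sum_i\|x_i-b\|^2=\int_{\Omega'}\int|z-b_v|^2d\mu_v\,dv+O\big(\sqrt{\lambda/M}\big).
\]
Only finitely many measures $\mu_v$ on $\CC$ can occur, and none is a point mass. So the right-hand side is $\gg1$ for large $M$, and hence $M\ll r\lambda$.
\end{proof}

\subsection{Abelian varieties}

\begin{prop}\label{AbelianProp}
Let $\iota:X\to\Acal$ be a nonconstant morphism to an abelian variety, and suppose that some archimedean $\mu_v$ is not smooth. If $y_1,\dots,y_M$ is a small set and the points $\iota(y_i)$ lie in a group $\Gamma$ of rank at most $r$, where $r\geq1$, then $M\ll r\lambda$. The constant depends only on $L$ and $\iota$.
\end{prop}
\begin{proof}
Let $\Theta$ be a canonically metrized symmetric ample bundle on $\Acal$, and write $|P|^2=\langle P,P\rangle$ for its height. For $P\in\Acal(\Qbar)$ put $Q_P=(\iota-P)^*\Theta$, so that $h_{Q_P}(y)=|\iota(y)-P|^2$. Up to constants, $Q_0-Q_P$ is the pullback of a canonically metrized, algebraically trivial bundle. Such a bundle has zero curvature on every curve \cite{YuanZhang}. Thus all the $Q_P$ have the same degree $d_Q>0$ and the same curvature. We apply Proposition~\ref{LocalProp} to $\{L,Q_0\}$, with any fixed $u$.

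The class of $Q_0-Q_P$ is the image of $P$ under a homomorphism of abelian varieties $\Acal\to\Pic^0(X)$. So $(\ref{Hodge})$ gives $\|Q_0-Q_P\|^2\ll|P|^2$. By $(\ref{DN})$, the number $\xi_i\cdot(Q_0-Q_P)$ differs from $2\langle\iota(y_i),P\rangle$ by a quantity which is independent of $i$. Choose $b\in\Acal(\Qbar)$ with $Mb=\sum\iota(y_i)$. A sum of squared deviations is least at the mean, so Theorem~\ref{Sieve} gives
\[
\sum_i\langle\iota(y_i)-b,P\rangle^2\ll\lambda|P|^2.
\]
By homogeneity and continuity this holds for all $P\in\Gamma\otimes\RR$. Summing over an orthonormal basis gives $\sum_i|\iota(y_i)-b|^2\ll r\lambda$.

Next let $N=Q_b-d_QL$. Its curvature is independent of $b$, and is nonzero at some archimedean place because the curvature of $Q_0$ is smooth there. Hence $\|N\|\gg1$ by $(\ref{Hodge})$. Since $Q_b^2\geq0$, we have $\|N\|^2\leq2d_Q\,L\cdot Q_b$. By $(\ref{DN})$, $\xi_i\cdot N=|\iota(y_i)-b|^2-L\cdot Q_b+O(1/M)$. Theorem~\ref{Sieve} now shows that, for large $M$,
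\[
\frac1M\sum_i|\iota(y_i)-b|^2\geq\frac{\|N\|^2}{2d_Q}-O\Big(\|N\|\sqrt{\lambda/M}+1/M\Big)\gg1.\qedhere
\]
\end{proof}

\subsection{The multiplicative group} In this subsection $y_1,\dots,y_M$ is a small set containing no zero or pole of $u$. In $L^2(\Omega\times\RR)$ consider the functions
\[
f_i(v,s)=\1_{Z_i(v)>s}-p(v,s).
\]
We also put
\begin{gather*}
q(v,s)=\tfrac1M\#\{i\mid Z_i(v)>s\},\qquad n(v,s)=\#\{i\mid|Z_i(v)|>s\},\\
T_i(v)=(|Z_i(v)|-\lambda\ell_v)^+.
\end{gather*}

\begin{lem}\label{TailLem}
The following hold, with constants depending only on $d_u$.

{\bf (a)} $\sum_i\langle f_i,\theta\rangle^2\ll H\lambda\|\theta\|^2$ for all $\theta\in L^2(\Omega\times\RR)$.

{\bf (b)} $\|q-p\|^2\ll H\lambda/M$. For $s>0$ we have $n(v,s)\leq M(2e^{-s/\ell_v}+\Delta(v,s))$, where $\|\Delta\|^2\ll H\lambda/M$.

{\bf (c)} $\sum_i\big(\int T_i\,dv-\eta\big)^2\ll H^2\lambda^2$.

{\bf (d)} For every integer $k\geq1$ there are sets $S_v\subset\{1,\dots,M\}$ with $|S_v|\leq k$ and $\int\sum_{i\notin S_v}T_i(v)\,dv\ll HM\lambda/k$.
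\end{lem}
\begin{proof}
By Proposition~\ref{LocalProp}~{\bf (b)} and the choice of $\epsilon_{i,v}$, on the closed support of $\rho_{i,v}$ we have
\begin{equation}\label{AlmostConstant}
|Z-Z_i(v)|\leq(2/M)\1_{v\mid\infty}.
\end{equation}

For {\bf (a)} we may assume that $\theta$ is a compactly supported step function. Put $F_v(s)=\int_{-\infty}^s\theta(v,s')\,ds'$ and $N=(\Ocal,F(Z))$. Then
\[
\xi_i\cdot N=\iint F_v(Z)\,d(\nu_{i,v}-\mu_v)\,dv,\qquad\langle f_i,\theta\rangle=\iint F_v(Z)\,d(\delta_{y_i}-\mu_v)\,dv.
\]
By $(\ref{AlmostConstant})$ and the Cauchy-Schwarz inequality, these differ by at most $\|\theta\|\sqrt{2/M}$. Now use $(\ref{RadialNorm})$ and Theorem~\ref{Sieve}.

For {\bf (b)}, take $\theta=q-p=\frac1M\sum f_i$ in {\bf (a)}, and note that $M\|\theta\|^4\leq\sum\langle f_i,\theta\rangle^2$. The second assertion follows from Proposition~\ref{LocalProp}~{\bf (c)}, with $\Delta(v,s)=|q-p|(v,s)+|q-p|(v,-s)$.

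For {\bf (c)}, take $m_v=\lambda\ell_v$ and $N=E_m-d_uL$. Then $\|N\|^2\ll H\lambda$ by $(\ref{Distance})$. By $(\ref{AlmostConstant})$ the functions $\rho_{i,v}$ vanish at the poles of $u$, and $D_i\cdot E_m=\int(Z_i-\lambda\ell_v)^+dv+O(1/M)$. By $(\ref{LE})$ and Proposition~\ref{LocalProp}~{\bf (c)}, $L\cdot E_m=\eta_\infty+O(H/M)$. Therefore
\[
\xi_i\cdot N=\int(Z_i-\lambda\ell_v)^+dv-\eta_\infty+O(H/M).
\]
Apply Theorem~\ref{Sieve}, repeat the argument with $1/u$, and add the two estimates.

For {\bf (d)}, let $s_v$ be the least $s\geq\lambda\ell_v$ with $n(v,s)\leq k$, and put $S_v=\{i\mid|Z_i(v)|>s_v\}$. Then
\[
\sum_{i\notin S_v}T_i(v)\leq\int_{\lambda\ell_v}^{s_v}n(v,s)\,ds\leq\frac1k\int_{\lambda\ell_v}^\infty n(v,s)^2\,ds.
\]
By {\bf (b)}, the integral of the right-hand side over $\Omega$ is $O(HM\lambda/k)$.
\end{proof}

\begin{prop}\label{TorusProp}
Let $\kappa>0$ and $r\geq1$, and suppose that the numbers $u(y_i)$ lie in a multiplicative group of rank at most $r$. The following hold, with constants depending only on $\kappa$ and $d_u$.
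\begin{quote}
{\bf (a)} If $\eta\geq\kappa H$, then $M\ll r\lambda$. \\
{\bf (b)} If $\beta\geq\kappa H$, then $M\ll r^{3/2}\lambda^2$. \\
{\bf (c)} If $\beta\geq\kappa H$ and $\eta=0$, then $M\ll r\lambda^2$.
\end{quote}
\end{prop}
\begin{proof}
The hypothesis implies that the functions $Z_i$ span a real vector space of dimension at most $r$.

We first prove {\bf (a)}. By Lemma~\ref{TailLem}~{\bf (c)}, for large $M$ at most $M/4$ indices have $\int T_i\,dv<\eta/2$. Choose $k\ll\lambda$ so large that the integral in Lemma~\ref{TailLem}~{\bf (d)} is at most $\eta M/16$. Then at most $M/4$ indices have $\int\1_{i\notin S_v}T_i\,dv>\eta/4$. Consequently the matrix
\[
A_{ji}=\int\1_{j\in S_v}\operatorname{sgn}(Z_j)\,Z_i\,dv
\]
has at least $M/2$ diagonal entries of size at least $\eta/4$. Its rank is at most $r$, and $\sum_{i,j}|A_{ji}|\leq k\sum_i\int|Z_i|\,dv\leq2kHM$. Lemma~\ref{RankLem}~{\bf (b)} and the Cauchy-Schwarz inequality give
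\[
r\geq\frac\eta4\cdot\frac{(M/2)^2}{2kHM}\gg\frac M\lambda.
\]

We prove {\bf (b)} and {\bf (c)} together. In each case we have sets $S_v$ with
\begin{equation}\label{TailHyp}
|S_v|\leq k,\qquad\int\sum_{i\notin S_v}T_i\,dv\ll\delta HM.
\end{equation}
In case {\bf (b)} take $k=\lceil(M\lambda)^{1/3}\rceil$ and $\delta=\lambda/k$, and use Lemma~\ref{TailLem}~{\bf (d)}. In case {\bf (c)} take $k=0$, $S_v=\emptyset$ and $\delta=\lambda/\sqrt M$, and use Lemma~\ref{TailLem}~{\bf (c)}.

\emph{Step 1: test functions.} Fix $R\geq1$ with $2e^{-R}\leq\kappa/4$. From now on, integrals over places are restricted to $\Omega'=\{v\mid\ell_v>0\}$. Write $[x]_a$ for the point of $[-a,a]$ nearest to $x$, and define
\[
B_i=[Z_i]_{R\ell_v},\quad Y_i=[Z_i]_{\lambda\ell_v},\quad b(v)=\int[Z]_{R\ell_v}d\mu_v,\quad w_i=\frac{B_i-b}{\ell_v}.
\]
Then $|w_i|\leq2R$ and $w_i=\ell_v^{-1}\int_{-R\ell_v}^{R\ell_v}f_i\,ds$. Given $g:\Omega'\to\RR$, Lemma~\ref{TailLem}~{\bf (a)} with $\theta=\ell_v^{-1}g(v)\1_{|s|\leq R\ell_v}$ gives
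\begin{equation}\label{BesselW}
\sum_j\Big(\int w_jg\,dv\Big)^2\ll H\lambda\int\frac{g^2}{\ell_v}\,dv.
\end{equation}
Since $\sum_iY_i^2=\int_0^{\lambda\ell_v}2s\,n(v,s)\,ds$ and $|b|\leq R\ell_v$, Lemma~\ref{TailLem}~{\bf (b)} gives
\begin{equation}\label{SecondMoment}
\sum_i\int\frac{(Y_i-b)^2}{\ell_v}\,dv\ll M\big(H+\|\Delta\|\sqrt{H\lambda^3}\big)\ll HM.
\end{equation}

\emph{Step 2: the diagonal.} By Proposition~\ref{LocalProp}~{\bf (c)}, the region $|s|>R\ell_v$ contributes at most $2He^{-R}\leq\beta/4$ to $\beta$. On the region $|s|\leq R\ell_v$, replacing $p$ by $q$ changes the integral by at most $\sqrt{2RH}\,\|q-p\|$, which is at most $\beta/4$ for large $M$. Hence
\begin{align*}
\frac1M\sum_j\int|B_j-b|\,dv&\geq\frac1{2M^2}\sum_{i,j}\int|B_i-B_j|\,dv\\
&=\int\int_{-R\ell_v}^{R\ell_v}q(1-q)\,ds\,dv\geq\frac\beta2.
\end{align*}
By the Cauchy-Schwarz inequality, $\sum_j\int\ell_vw_j^2\,dv\geq\kappa^2HM/4$.

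By $(\ref{TailHyp})$, there is a set $J$ containing all but at most $\kappa^2M/(64R^2)$ of the indices, such that
\begin{equation}\label{GoodIndices}
\int\1_{i\notin S_v}T_i\,dv\ll\delta H\qquad\text{for }i\in J.
\end{equation}
Since $w_j^2\leq4R^2$ and $k=o(M)$, it follows for large $M$ that
\begin{equation}\label{Diagonal}
\sum_{j\in J}\int\1_{j\notin S_v}\ell_vw_j^2\,dv\geq\kappa^2HM/8.
\end{equation}

\emph{Step 3: sampling.} Form a random set $I\subset J$ by including each index independently with probability $\alpha=1/(2k+2)$. Let $\Omega_I=\{v\in\Omega'\mid S_v\cap I=\emptyset\}$, and consider the matrix
\[
A_{ji}=\int_{\Omega_I}w_j\,(Z_i-b)\,dv\qquad(i,j\in I).
\]
Its rank is at most $r+1$. Since $|b|\leq R\ell_v$, we have $w_j(Z_j-b)\geq\ell_vw_j^2$. If $j\in J\setminus S_v$, then the probability that $j\in I$ and $v\in\Omega_I$ is at least $\alpha(1-k\alpha)\geq\alpha/2$. So $(\ref{Diagonal})$ gives
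\[
\mathbb E\tr A\gg\alpha HM.
\]

Now write $Z_i-b=(Y_i-b)+(Z_i-Y_i)$, and note that $|Z_i-Y_i|=T_i$. For $i\in I$ and $v\in\Omega_I$ we have $i\notin S_v$. So by $(\ref{GoodIndices})$ the second term contributes $O(\delta H)$ to each entry of $A$. To the first term apply $(\ref{BesselW})$ with $g=\1_{\Omega_I}(Y_i-b)$. This gives
\[
\sum_{i,j\in I}A_{ji}^2\ll H\lambda\sum_{i\in I}\int\frac{(Y_i-b)^2}{\ell_v}\,dv+|I|^2\delta^2H^2.
\]
By $(\ref{SecondMoment})$, and since $\alpha M\geq1$, the right-hand side has expectation $\ll H^2(\alpha M\lambda+\alpha^2M^2\delta^2)$. Lemma~\ref{RankLem}~{\bf (a)} and the inequality $(\mathbb E\tr A)^2\leq\mathbb E[(\tr A)^2]$ now yield
\[
1\ll r\Big(\frac{(k+1)\lambda}{M}+\delta^2\Big).
\]
The expression in parentheses is $O(\lambda^{4/3}M^{-2/3})$ in case {\bf (b)} and $O(\lambda^2/M)$ in case {\bf (c)}. This completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{MainThm} and \ref{UniformThm}} We use the following theorem of Zdunik \cite{Zdunik}: if the canonical measure of a non-exceptional complex rational map has Hausdorff dimension $a$, then it is singular with respect to $a$-dimensional Hausdorff measure. In particular, it is not absolutely continuous with respect to area, or with respect to length on a finite union of analytic arcs.

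\begin{proof}[Proof of Theorem~\ref{MainThm}]
Let $X$ be the smooth projective model of $\Ccal$, let $\pi:X\to\PP^1$ and $\iota:X\dashrightarrow G$ be the projections, and lift the points in question to $X$.

Suppose first that $\iota$ induces a nonconstant morphism to the abelian quotient of $G$. The archimedean measures $\mu_v$ are not smooth, by Zdunik's theorem applied to $\pi_*\mu_v$. So Proposition~\ref{AbelianProp} gives $M\ll r\lambda$.

Otherwise the image of $\iota$ lies in a translate $P_0+T$ of the maximal torus $T$ of $G$. Composing $\iota-P_0$ with a suitable character of $T$ gives a nonconstant function $u$. Its values at our points lie in the image of $(\Gamma+\ZZ P_0)\cap T$, which has rank at most $r+1$. If $\eta>0$, apply Proposition~\ref{TorusProp}~{\bf (a)}. If $\eta=0$ and $\beta>0$, apply Proposition~\ref{TorusProp}~{\bf (c)}. If $\eta=\beta=0$, then $(\ref{Median})$ and $(\ref{Hodge})$ give $d_u\mu_v=c_1(E_m)_v$ for all $v$. At an archimedean place the right-hand side is the pullback by $u$ of the uniform measure on a circle. Then $\pi_*\mu_v$ is absolutely continuous with respect to length on finitely many analytic arcs, contrary to Zdunik's theorem.
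\end{proof}

\noindent
{\em Remark.} The proof shows that only Latt\`es maps need to be excluded when $G$ is an abelian variety, and only power and Chebyshev maps when $G$ is a torus.

\begin{proof}[Proof of Theorem~\ref{UniformThm}]
By $\S$~\ref{SpecSect} we may work over $\Qbar$. Take $X=\PP^1$ and $\pi=u=z$. Replacing $\psi$ by $\psi_c(z)=c^{-1}\psi(cz)$ does not change $\eta$ or $\beta$, and the rescaled points lie in a group of rank at most $r+1$. We will choose $c$ so that
\begin{equation}\label{Normalized}
1+h(\psi_c)\ll_d\eta+\beta.
\end{equation}

Let $m_v$ be a median of $Z$, and put $\gamma=\|E_m-L_\psi\|^2$. Then $\gamma\leq\eta+2\beta$ by $(\ref{Median})$, and $|\int m_v\,dv|\leq\gamma$ by $(\ref{LE})$ and $(\ref{Distance})$. Subtracting $\int m_v\,dv$ from $m$ at the archimedean places gives a finitely supported function with integral zero. By the $S$-unit theorem, this function is approximated arbitrarily well by functions $\log|c|_v$, with $c$ a root of an $S$-unit. So for any $\epsilon>0$ we can choose $c\in\Qbar^\times$ with
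\[
\|E_m-E_{\log|c|}\|^2=\int\big|m_v-\log|c|_v\big|\,dv\leq\gamma+\epsilon,
\]
where the equality comes from $(\ref{RadialNorm})$. The map $z\mapsto cz$ pulls back $E_{\log|c|}$ to $L_\sigma$, and $L_\psi$ to $L_{\psi_c}$. Hence
\[
2\langle\sigma,\psi_c\rangle=\|E_{\log|c|}-L_\psi\|^2\leq4(\gamma+\epsilon).
\]
If $\epsilon$ is small enough in terms of $d$, Lemma~\ref{GapLem} now gives $(\ref{Normalized})$.

Replace $\psi$ by $\psi_c$. By $(\ref{Normalized})$ and the last part of Proposition~\ref{LocalProp}, we have $\max\{\eta,\beta\}\geq\kappa H$ with $\kappa>0$ depending only on $d$. Parts {\bf (a)} and {\bf (b)} of Proposition~\ref{TorusProp} give the first bound of the theorem. If $0$ and $\infty$ are preperiodic, then $\eta=0$, and part {\bf (c)} gives the second.
\end{proof}

\section{Examples}\label{ExampleSection}

\subsection{Cyclotomic numbers} Let $n$ be the product of the first $k$ primes, and let $D$ be the degree of the $n$-th cyclotomic field. By Mertens' theorem, $n\gg D\log\log D$. The $n$-th roots of unity are preperiodic for $\sigma$ and span a $\QQ$-vector space of dimension $D$. So the bound in Theorem~\ref{LinearThm} cannot be replaced by $o(r\log\log r)$.

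The map $\psi(z)=z(4-z)$ fixes $0$ and $\infty$, and sends $2-\zeta-\zeta^{-1}$ to $2-\zeta^2-\zeta^{-2}$. The $n$-th roots of unity $\zeta\neq1$ therefore give $\lfloor n/2\rfloor$ nonzero preperiodic points. Each of these is a unit of the cyclotomic field, or has a power which is a unit times a prime divisor of $n$. They generate a group of rank at most $D/2+k$, so the same conclusion holds for the second bound of Theorem~\ref{UniformThm}.

\subsection{Elliptic curves} Let $E$ be a complex elliptic curve in Weierstrass form. The $x$-coordinates of its torsion points are the preperiodic points of the degree $4$ Latt\`es map induced by doubling. By Theorem~\ref{UniformThm}, at most $C(4)r^{3/2}\log^2r$ of them lie in any multiplicative group of rank $r\geq2$.

In the other direction, let $E$ and a non-exceptional map $\psi$ be defined over $\Qbar$. By Theorem~\ref{MainThm}, any $M$ points of $E$ with $\psi$-preperiodic $x$-coordinates generate a group of rank $\gg M/\log M$, once $M$ is large.

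\subsection{Galois orbits and iterated preimages} Let $\psi$ be a non-exceptional map over a number field $K$, and apply Theorem~\ref{MainThm} with $G=\GG_m$ and $\Ccal$ the diagonal. If $x$ is preperiodic and $D=[K(x):K]$ is large, then the conjugates of $x$ over $K$ generate a multiplicative group of rank $\gg D/\log^2D$. If $\psi$ is a polynomial, Theorem~\ref{LinearThm} shows that they also span a $\QQ$-vector space of dimension $\gg D/\log D$.

Finally, suppose that $a\in\PP^1(K)$ is not a critical value of any iterate of $\psi$. The set $\psi^{-n}(a)$ consists of $d^n$ points of height $h_\psi(a)/d^n$, so for large $n$ it contains a small set of size $\gg d^n$. Its finite nonzero elements therefore generate a multiplicative group of rank $\gg d^n/n^2$.

\end{document}
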